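# Wilks' theorem with n/log n parameters: the sharp threshold for the analysis of deviance

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how many parameters a generalized linear model can have before chi-square inference becomes impossible. The design is fixed and arbitrary, no sparsity is assumed, and the conditions involve only the maximal leverage $h$, which is of order $p/n$ for balanced designs. The ordinary deviance test of $k$ restrictions is valid when $ph=o(\sqrt k)$, and this is sharp. We correct it by averaging fits with random *complex* weights. For logistic regression, the corrected deviance has the classical chi-square null law and power whenever $h\log n$ is below a constant, and the corrected estimator is efficient for every linear contrast. Conversely, there are balanced designs with $h\log n\le41$ in which no test detects certain alternatives of noncentrality at least $\sqrt n$. The threshold is therefore $p\asymp n/\log n$. For unbounded responses the positive results hold when $h\log^4n\to0$.

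## 1. Introduction

### 1.1 The problem

Let $Y_1,\dots,Y_n$ be independent, with densities $\exp\{y\theta_i-b(\theta_i)\}$ with respect to a fixed nondegenerate measure, and put $\mu=b'$. Fix a compact interval $J$ in the interior of the natural parameter space. The model is
$$\theta\in\Theta=L\cap J^n,$$
where $L$ is the column space of a fixed $n\times p$ matrix $X$ of rank $p$. The null hypothesis is $\theta\in L_0$, a subspace of $L$ of codimension $k\ge1$.

Let $P$ and $P_0$ be the orthogonal projections onto $L$ and $L_0$. The maximal leverage is $h=\max_iP_{ii}\ge p/n$. We call a sequence of designs *balanced* if $h=O(p/n)$.

Series fits of partially linear and additive models are of this form, with $p$ and $k$ both growing. Hastie and Tibshirani [9] noted that the distribution theory of deviance tests for additive models was undeveloped. Härdle and Huang [8] took up the question for one smooth term and a fixed number of linear covariates. They left open power, several smooth terms, and a diverging number of covariates. We address the question underlying all three: for which $(n,p,k)$ is a chi-square analysis of deviance possible?

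### 1.2 Previous results

**The ordinary statistic.** Portnoy [17] proved Wilks' theorem for a simple hypothesis in i.i.d. exponential families when $p^{3/2}/n\to0$. Fan, Zhang and Zhang [7] established nonparametric versions. Chardon, Pathak and Zhivotovskiy [6] recently showed that $p^{3/2}/n\to0$ is necessary and sufficient in logistic regression with Gaussian covariates, $\theta=0$ and $k=p$. For arbitrary designs they determine worst-case quantiles up to constant factors.

**Gaussian covariates.** For logistic regression with $p\asymp n$ and fixed $k$, Sur, Chen and Candès [19] obtained a rescaled chi-square limit. Their theory relies on the law of the covariates.

**Bias correction.** For i.i.d. $Z$-estimators, including generalized linear models, Lin et al. [12] show that the jackknife gives valid inference up to about $p=n^{2/3}$. Bonhomme, Jochmans and Weidner [1] construct corrections of any fixed order $q$ when the nuisance parameters come in blocks of bounded dimension. In a panel with $N$ units and $T$ periods, they need $N=o(T^q)$. For smooth functionals in i.i.d. models, Koltchinskii [10] reaches $p\le n^\alpha$ with $\alpha<1$. Chang and Kuchibhotla [5] reach $p\log^2n=o(n)$ for precision matrices and linear projection parameters.

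To my knowledge, no earlier result gives efficient inference near $p=n/\log n$ for arbitrary designs in a nonlinear generalized linear model, or locates the point where it becomes impossible.

### 1.3 New results

We write $|\cdot|$ for the Euclidean norm and $\circ$ for the coordinatewise product. Scalar functions act on vectors coordinatewise. Put
$$W=\operatorname{diag}\mu'(\theta_i),\qquad \xi=Y-\mu(\theta),\qquad Z=W^{-1/2}\xi,\qquad V=X(X^\top WX)^{-1}X^\top .$$
The matrix $V$ is the Cramér–Rao bound for $\theta$, and $cP\preceq V\preceq CP$. Define $V_0$ in the same way from $L_0$, and set
$$M=V-V_0,\qquad Q=W^{1/2}MW^{1/2}.$$
Then $Q$ is an orthogonal projection of rank $k$, and $Q_{ii}\le Ch$.

The usual deviance difference $\Lambda$ is twice the log likelihood ratio. It equals $D(\hat\theta,\hat\theta_0)$ at the two maximum likelihood fits, where
$$D(u,v)=2\sum_i\{\mu(u_i)(u_i-v_i)-b(u_i)+b(v_i)\}.$$

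Let $\Theta^\circ$ consist of those $\theta\in\Theta$ whose Kullback–Leibler projection $\theta^\circ\in L_0$, defined by $P_0\mu(\theta^\circ)=P_0\mu(\theta)$, also lies in $J^n$. It contains every null point. The noncentrality is
$$\Delta^2=D(\theta,\theta^\circ)\asymp|\theta-\theta^\circ|^2 .$$

Section 2 defines an estimator $\bar\theta$ and a corrected deviance $\bar\Lambda$, each computed from $B$ reweighted fits.

**Theorem 1 (Wilks' theorem restored).** Fix the family, $J$ and $A\ge1$. There are constants $c_0,C>0$, depending only on these, with the following property. Let $n\ge3$.

- If the responses are bounded, assume $h\log n\le c_0$ and put $\tau=1$.
- Otherwise, assume $h\log^4n\le c_0$ and put $\tau=\log n$.

Let $\varepsilon=\tau^4h+\tau^2/B$.

**(a)** For every $\theta\in\Theta$ and $a\in\mathbb R^n$,
$$|\mathbb E\bar\theta-\theta|\le Cn^{-A},\qquad \mathbb E\{a^\top(\bar\theta-\theta-V\xi)\}^2\le C\varepsilon\,a^\top Va .$$

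**(b)** For every $\theta\in\Theta^\circ$ there is a vector $\nu$ in the range of $Q$, with $|\nu|=\Delta$, such that
$$|\mathbb E\bar\Lambda-k-\Delta^2|\le Cn^{-A},\qquad \mathbb E\big(\bar\Lambda-|QZ+\nu|^2\big)^2\le C\varepsilon(k+\Delta^4).$$

**(c)** Consider any sequence of such problems with $\varepsilon\to0$. If $a^\top Va>0$, then
$$a^\top(\bar\theta-\theta)/(a^\top Va)^{1/2}\Rightarrow N(0,1).$$
If $\theta\in\Theta^\circ$ and $\Delta^2=O(\sqrt k)$, in particular under the null hypothesis, then
$$\sup_x\big|\mathbb P(\bar\Lambda\le x)-\mathbb P(\chi^2_k(\Delta^2)\le x)\big|\to0 .$$
At any fixed level, the test that refers $\bar\Lambda$ to $\chi_k^2$ has the classical $\chi^2_k(\Delta^2)$ power function up to $o(1)$, uniformly on $\Theta^\circ$.

There is no restriction on $k$. The next theorem shows that the logarithm in the condition $h\log n\le c_0$ is necessary.

**Theorem 2 (impossibility).** Consider logistic regression with $J\supseteq[0,2]$. For all large $n$ there is a design with $k=1$ and $h\sim p/n\sim40/\log n$, together with finite sets $\Theta_0\subset L_0\cap J^n$ and $\Theta_1\subset\Theta^\circ$, such that $\Delta^2\ge\sqrt n$ on $\Theta_1$ and every randomized test $\phi$ satisfies
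$$\min_{\theta\in\Theta_1}\mathbb E_\theta\phi\le\max_{\theta\in\Theta_0}\mathbb E_\theta\phi .$$

The uncorrected test breaks down much earlier.

**Theorem 3 (the ordinary deviance).** If $ph/\sqrt k\to0$, then under the null hypothesis
$$\sup_x|\mathbb P(\Lambda\le x)-\mathbb P(\chi_k^2\le x)|\to0 .$$
For every sequence of values of $k$ and every $\gamma>0$, there are Poisson designs with $h=p/n\to0$ and $ph/\sqrt k\to\gamma$ for which the size of the ordinary test has lower limit above its nominal level.

For balanced designs the ordinary threshold is thus $p^2\asymp n\sqrt k$. It runs from $p\asymp n^{1/2}$ at $k=1$ to $p\asymp n^{2/3}$ at $k=p$.

### 1.4 The idea

We use independent complex weights with $\mathbb Ew_i\neq0$ and $\mathbb Ew_i^j=0$ for all $j\ge2$. Averaging a holomorphic function over $w_i$ keeps only its constant and linear Taylor terms. The response $Y_i$ enters the weighted likelihood equation only through $w_iY_i$, so the averaged fit is affine in each $Y_i$. Its expectation is therefore its value at $Y=\mathbb EY$, where the fit is exact. This removes the bias to all orders at once. The main work is to show that the fits stay in the region where they are holomorphic.

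Imaginary noise was used by Stefanski [18] for unbiased estimation of functions of a normal mean. Averaging reweighted fits is a form of Breiman's bagging [3]. I have not seen these weights used before.

## 2. The procedure

Write $L^{\mathbb C}=L+iL$. Since $z_l=(Pe_l)^\top z$ for $z\in L^{\mathbb C}$,
$$|z|_\infty\le\sqrt h\,|z|\qquad(z\in L^{\mathbb C}).\tag{1}$$

**Extending the mean function.** Choose $r,\kappa>0$ so that $b$ is holomorphic near the rectangle
$$U'=\{x+iy:\operatorname{dist}(x,J)\le2r,\ |y|\le2r\},$$
with $\operatorname{Re}\mu'\ge2\kappa$ and $|\operatorname{Im}\mu'|\le\kappa$ on $U'$. Let $U$ be the same rectangle with $r$ in place of $2r$.

Choose $\pi(x+iy)=s_1(x)+is_2(y)$ that maps $\mathbb C$ into $U'$ and is the identity on $U$. Here the $s_j$ are real $C^2$ functions with $0\le s_j'\le1$ and bounded second derivatives. Put
$$g(z)=\mu(\pi(z)),\qquad f(z)=g(z)+2\kappa(z-\pi(z)).$$
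Both functions equal $\mu$ on $U$. As maps of $\mathbb R^2$ they have bounded first and second derivatives, and $g$ is bounded.

The Jacobian of $f$ is a diagonal matrix with entries at least $2\kappa$, plus a matrix of norm at most $\kappa$ coming from $\operatorname{Im}\mu'$. Hence
$$\operatorname{Re}\big[\overline{(z-z')}\,(f(z)-f(z'))\big]\ge\kappa|z-z'|^2 .\tag{2}$$

**The weights.** Fix $R\ge4$ with $80(R+1)\max_{U'}|\mu'|\le\kappa R^2$. Put $\eta=8/R^2$ and $\omega=1-\eta$. Let $w_1,\dots,w_n$ be i.i.d. and independent of $Y$. Each equals $1$ with probability $\omega$. Otherwise it equals $Re^{i\varphi}$, where $\varphi$ has density
$$\frac1{2\pi}\Big(1-\frac{2\omega}{\eta}\sum_{j\ge2}R^{-j}\cos j\varphi\Big).$$
The bracket lies in $[2/3,4/3]$. Direct integration gives $\mathbb Ew_i=\omega$ and $\mathbb Ew_i^j=0$ for $j\ge2$.

For $F(z)=\sum c_jz^j$ holomorphic near the disc $|z|\le R$, it follows that
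$$\mathbb EF(w_i)=F(0)+\omega F'(0),\qquad \operatorname{Var}F(w_i)\le C\,\mathbb E|F'(w_i)|^2 .\tag{3}$$
For the inequality, Parseval's identity and Cauchy–Schwarz give $\mathbb E|F-c_0|^2\le2\sum_{j\ge1}|c_j|^2R^{2j}$, while $\mathbb E|F'|^2\ge(2\eta/3)\sum_j j^2|c_j|^2R^{2j-2}$.

**The fits.** Let
$$\lambda(w)=\max_{z\in L,\ |z|=1}\ \sum_{i:\,w_i\ne1}z_i^2 .$$
Call $x=(w,y)$, with all $|w_i|\le R$, *admissible* if $\lambda(w)\le5\eta$. Put
$$\psi_x(z)=f(z)+(w-1)\circ g(z)-w\circ y .$$
By (2) and the choice of $R$, every admissible $x$ satisfies
$$\operatorname{Re}\langle z-z',\psi_x(z)-\psi_x(z')\rangle\ge\tfrac\kappa2|z-z'|^2\qquad(z,z'\in L^{\mathbb C}).\tag{4}$$

Thus $z\mapsto z-tP\psi_x(z)$ is a contraction of $L^{\mathbb C}$ for a small fixed $t>0$. By this and the same argument on $L_0^{\mathbb C}$, the equations
$$P\psi_x(u)=0,\qquad P_0f(v)=P_0f(u)\tag{5}$$
have unique solutions $u\in L^{\mathbb C}$ and $v\in L_0^{\mathbb C}$. They are Lipschitz in $y$ and are computed by geometrically convergent iterations.

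Call $x$ *accepted* if it is admissible and $u,v\in U^n$. Then the first equation in (5) is the weighted likelihood equation $X^\top[w\circ(y-\mu(u))]=0$.

Draw $B$ independent weight vectors, take $y=Y$, and define
$$\bar\Lambda=k+\text{average of }\operatorname{Re}D(u,v)\mathbf 1_{\rm acc},\qquad \bar\theta=\text{average of }\operatorname{Re}u\,\mathbf 1_{\rm acc}.$$
For $\bar\theta$, acceptance is checked on $u$ only. Formally this is the case $L_0=L$, $v=u$, $\theta^\circ=\theta$, which we allow in Sections 3–5.

## 3. Preliminaries

### 3.1 Tools

In the first two statements, $x$ has independent coordinates and $x^i$ differs from $x$ only in coordinate $i$. For us a coordinate is usually a pair $(w_i,y_i)$.

- **Efron–Stein** [2, Theorem 3.1]. If $x^i$ is obtained by independent resampling, then $\operatorname{Var}F\le\sum_i\mathbb E\operatorname{Var}_iF=\frac12\sum_i\mathbb E|F(x)-F(x^i)|^2$.
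- **One-sided bounded differences** [2, Theorem 6.7]. If $\sum_i(F(x)-F(x^i))_+^2\le\sigma^2$ for all $x$ and all choices of the $x^i$, then $\mathbb P(F\ge\mathbb EF+s)\le e^{-s^2/(2\sigma^2)}$.
- **Matrix Chernoff** [20, Theorem 1.1]. Let independent positive semidefinite $p\times p$ matrices have norms at most $h$, and let their sum have mean $\eta I$. Then the sum has norm at least $2\eta$ with probability at most $p(e/4)^{\eta/h}$.
- **Invariance principle** [16, Theorem 2.1]. Let the $Z_i$ be independent and standardized, with bounded third absolute moments. Let $F=\sum_{1\le|S|\le2}c_S\prod_{i\in S}z_i$ satisfy $\max_i\sum_{S\ni i}c_S^2\le\delta\sum_Sc_S^2$. Then the Kolmogorov distance between $F(Z)$ and $F$ of a standard Gaussian vector is $O(\delta^{1/16})$.

A quantity is *negligible* if it is $O(n^{-A'})$, where $A'$ can be made as large as we wish by decreasing $c_0$. Fixed powers of $n$ do not affect negligibility. Since $h\ge1/n$, negligible terms can be absorbed into bounds of order $h$.

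### 3.2 Reduction to bounded responses

Uniformly on $\Theta$ we have $\mathbb Ee^{c|Y_i|}\le C$. Fix a large $A'$. Let $E_i$ be the union of $\{|Y_i|>C_1\log n\}$ and an independent event of probability $n^{-A'}$, with $C_1$ chosen so that $\mathbb P(E_i)\le2n^{-A'}$. On $E_i$, replace $Y_i$ by $\mathbb E[Y_i\mid E_i]$, which is $O(\log n)$ by Jensen's inequality.

This preserves the means exactly and does not increase absolute moments of order at least one. It changes the sample with negligible probability. All statistics in Theorem 1 have fourth moments polynomial in $n$, so the mean and mean-square estimates below transfer back to the original sample.

After multiplying $\tau$ by a constant, we therefore assume until the end of Section 6.2 that
$$|Y_i|\le\tau,\qquad \mathbb EY_i=\mu(\theta_i),\qquad \mathbb EY_i^4\le C,$$
and that $\tau^2h\log n$ and $\tau^4h$ are sufficiently small. All points $x$ have $|y_i|\le\tau$.

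### 3.3 Changing one observation

For admissible $x$, let $K$ denote $P$ followed by the inverse of $P\psi_x'(u)$ on $L^{\mathbb C}$, where $\psi_x'$ is the real Jacobian. By (4), $K$ is a real-linear map of norm at most $2/\kappa$. At accepted points it is the complex symmetric matrix
$$K=X\big(X^\top\operatorname{diag}(w\circ\mu'(u))X\big)^{-1}X^\top .\tag{6}$$

For a family of vectors $\delta=(\delta^1,\dots,\delta^n)$, put $\|\delta\|=\sup\{|\sum_it_i\delta^i|:t\in\mathbb R^n,\ |t|=1\}$. Taking real and imaginary parts gives
$$\sum_i|\langle a,\delta^i\rangle|^2\le2|a|^2\|\delta\|^2 .\tag{7}$$

**Lemma 1.** Let $x,x^1,\dots,x^n$ be admissible, where $x^i$ replaces $(w_i,y_i)$ by $(w_i',y_i')$. Put $\delta^i=u(x^i)-u(x)$. Then, for all $i$ and $l$,
$$|\delta^i|_\infty\le C\tau h,\qquad \sum_i|\delta_l^i|^2\le C\tau^2h .\tag{8}$$
The increments of $v$ also satisfy (8). Moreover $\delta^i=K(\sigma_ie_i+N^i)$, where $\|N\|\le C\tau^2h$ and
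$$\sigma_i=w_i'y_i'-w_iy_i-(w_i'-w_i)\,g(u_i+\delta_i^i).$$

*Proof.* Subtracting the two estimating equations gives
$$P[\psi_x(u+\delta^i)-\psi_x(u)]=\sigma_iPe_i .$$
Since $|\sigma_i|\le C\tau$, (4) yields $|\delta^i|\le C\tau\sqrt h$. Then (1) gives the first bound in (8).

Taylor's formula gives $\delta^i=K(\sigma_ie_i+N^i)$ with $|N_l^i|\le C|\delta_l^i|^2$. The matrix $(|N_l^i|)$ has sums over $l$ at most $C\tau^2h$. By (7) with $a=Pe_l$, its sums over $i$ are at most $Ch\|\delta\|^2$. Schur's test gives $\|N\|\le C\tau h\|\delta\|$. Therefore
$$\|\delta\|\le C\tau+C\tau h\|\delta\| .$$
As $\tau h$ is small, $\|\delta\|\le C\tau$. This proves the remaining claims for $u$.

The increments $\tilde\delta^i$ of $v$ solve
$$P_0[f(v+\tilde\delta^i)-f(v)]=P_0[f(u+\delta^i)-f(u)].$$
The right sides have lengths at most $C\tau\sqrt h$. By the same Taylor and Schur estimates, they have family norm at most $C\tau$. These are the only properties of $\sigma_iPe_i$ used above, so the argument applies again, with (2) in place of (4). ∎

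Call $x$ *safe* if
$$\lambda(w)\le4\eta,\qquad |u-\theta|_\infty\le r/2,\qquad |v-\theta^\circ|_\infty\le r/2 .$$
Let $G_i$ be the event that setting $w_i=0$ gives an admissible point whose fits are within $3r/4$ of $\theta$ and $\theta^\circ$ in the sup norm. This event does not depend on $(w_i,y_i)$.

**Lemma 2.** A safe point lies in every $G_i$. On $G_i$, every value of $(w_i,y_i)$ gives an accepted point, and the fits are holomorphic in $w_i$ on the disc $|w_i|\le R$, with
$$\partial u/\partial w_i=(y_i-\mu(u_i))Ke_i,\qquad \partial u/\partial y_i=w_iKe_i .\tag{9}$$
If $T$ is one of $u_l$, $v_l$ or $D(u,v)$, then $\mathbb E_{w_i}T$ is an affine function of $y_i$ on $G_i$.

*Proof.* Changing one weight changes $\lambda$ by at most $h\le\eta$. Among all values of $w_i$, the value $0$ maximizes $\lambda$. By (8), changing one pair moves each coordinate of the fits by less than $r/4$. This proves the inclusion and the acceptance claim, with the fits in the interior of $U^n$.

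In that region the equations (5) are holomorphic, with invertible Jacobians. The implicit function theorem and uniqueness give holomorphy, including continuation across $|w_i|=R$, and they give (9).

At $w_i=0$, none of $u,v,K$ depends on $y_i$. So at $w_i=0$ the value of $T$ is constant in $y_i$, and $\partial T/\partial w_i$ is affine in $y_i$ by (9) and the chain rule. Now apply (3). ∎

## 4. The fits are safe and almost unbiased

**Proposition 3.** The point $(w,Y)$ is safe except with negligible probability. The expectations of $u_l\mathbf 1_{\rm acc}$, $v_l\mathbf 1_{\rm acc}$ and $D(u,v)\mathbf 1_{\rm acc}$ differ negligibly from $\theta_l$, $\theta_l^\circ$ and $\Delta^2$. Finally,
$$\mathbb E\big(|u_l-\theta_l|^4+|v_l-\theta_l^\circ|^4\big)\mathbf 1_{\rm safe}\le C\tau^4h^2 .\tag{10}$$

*Proof.* Safety implies small bias, and small bias implies safety. We close this circle by switching on the noise continuously.

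*Step 1: concentration.* Put $S_l(x)=1$ if $\lambda\ge4\eta$. Otherwise put
$$S_l(x)=\min\Big\{1,\ \max\Big(\frac{(\lambda-2\eta)_+}{2\eta},\ \frac{2|u_l-\theta_l|}r,\ \frac{2|v_l-\theta_l^\circ|}r\Big)\Big\}.$$
If all $S_l<1$, then $x$ is safe. We claim that $\sum_i(S_l(x)-S_l(x^i))_+^2\le C\tau^2h$ for all $x$ and all choices of the $x^i$.

Suppose first that $\lambda\ge4\eta$, or that the first term attains the maximum. Let $z$ be a unit vector attaining $\lambda(w)$. Changing pair $i$ lowers $\lambda$ by at most $z_i^2$, and $\sum_i z_i^4\le h$ by (1). This gives the claim. In the remaining case $\lambda<4\eta$, so all the $x^i$ are admissible, and the claim follows from (8).

Hence, whenever the pairs $(w_i,y_i)$ are independent,
$$\mathbb P(S_l\ge\mathbb ES_l+s)\le\exp\{-cs^2/(\tau^2h)\}.\tag{11}$$

*Step 2: the path.* For $0\le t\le n$, let $x_t=(w,y^t)$, where
$$y_i^t=\mu(\theta_i)+\min\{1,(t-i+1)_+\}\,\xi_i .$$
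This switches on the noise one observation at a time, as in Lindeberg's method. The function $a(t)=\max_l\mathbb ES_l(x_t)$ is continuous.

By the matrix Chernoff bound, $\mathbb P(\lambda>2\eta)$ is negligible. At $t=0$, every admissible $w$ gives $u=\theta$ and $v=\theta^\circ$. So $a(0)$ is negligible.

*Step 3: self-improvement.* Suppose $a(s)\le1/2$ for all $s\le t$. By (11), each such $x_s$ is unsafe with probability at most
$$\epsilon_1=n\exp\{-c/(4\tau^2h)\},$$
which is negligible.

Let $T$ be one of the three statistics in the proposition, so that $|T|\le Cn$. Take $s\le t$ with $s\in[i-1,i]$. The points $x_s$ and $x_{i-1}$ differ only in $y_i$, by an independent centered amount. They share the event $G_i$, and $\mathbb P(G_i^c)\le\epsilon_1$. Lemma 2 gives
$$\mathbb E\,T(x_s)\mathbf 1_{G_i}=\mathbb E\,T(x_{i-1})\mathbf 1_{G_i}.$$
Telescoping,
$$|\mathbb ET(x_t)-\mathbb ET(x_0)|\le Cn^2\epsilon_1 .$$
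Thus the three biases are negligible at time $t$.

If $x_t$ is safe, all its one-pair modifications are accepted. Efron–Stein and (8) therefore bound the variances of $u_l\mathbf 1_{\rm acc}$ and $v_l\mathbf 1_{\rm acc}$ by $C\tau^2h+Cn\epsilon_1$. Combining this with the bias bound and the bound on $\mathbb P(\lambda>2\eta)$ gives
$$a(t)\le C\tau\sqrt h\le1/4 .$$

By continuity, $a$ never reaches $1/2$. All conclusions of Step 3 therefore hold at $t=n$. Finally, (11) and $a(n)\le C\tau\sqrt h$ give $\mathbb ES_l^4\le C\tau^4h^2$, which implies (10). ∎

## 5. Proof of Theorem 1(a)

The bias bound is contained in Proposition 3. Put
$$\rho=u\mathbf 1_{\rm acc}-\theta-\omega^{-1}V(w\circ\xi).$$
We prove that
$$\mathbb E|a^\top\rho|^2\le C\tau^4h|a|^2\qquad(a\in\mathbb R^n).\tag{12}$$

The variables $w_i-\omega$ are independent, centered and bounded. So for every fixed vector $t$,
$$\mathbb E|P((w-\omega)\circ t)|^2\le C\sum_iP_{ii}|t_i|^2\le Ch|t|^2 .\tag{13}$$

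Let $z=Va/\omega\in L$. At a safe point, (6) gives $Ka=K(\omega Wz)$ and $z=K(w\circ\mu'(u)\circ z)$. Hence
$$z-Ka=K\big[(w-\omega)\circ Wz+w\circ(\mu'(u)-\mu'(\theta))\circ z\big].$$
Since $K=KP$, (10) and (13) imply
$$\mathbb E|Ka-z|^2\mathbf 1_{\rm safe}\le C\tau^2h|a|^2 .\tag{14}$$

Now resample pair $i$ at a safe point. In Lemma 1,
$$\sigma_i=w_i'\xi_i'-w_i\xi_i+O(|u_i-\theta_i|+\tau h).$$
Using the symmetry of $K$, we get
$$a^\top\{\rho(x^i)-\rho(x)\}=(Ka-z)_i\sigma_i+a^\top KN^i+O\big(|z_i|(|u_i-\theta_i|+\tau h)\big).$$
Square, sum over $i$, and take expectations on the safe event. The first term contributes at most $C\tau^4h|a|^2$, by (14). The second contributes at most $C\tau^4h^2|a|^2$, by (7). The third contributes at most $C\tau^2h|a|^2$, by (10). The unsafe contribution and $\mathbb E\rho$ are negligible, so Efron–Stein proves (12).

Given $Y$, the mean of $\bar\theta-\theta-V\xi$ is $\operatorname{Re}\mathbb E_w\rho$, which is controlled by (12) and Jensen's inequality. The expected conditional variance of $a^\top\bar\theta$ is at most
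$$B^{-1}\mathbb E|a^\top(u\mathbf 1_{\rm acc}-\theta)|^2\le C|a|^2/B .$$
Since $\bar\theta-\theta-V\xi\in L$, we may replace $a$ by $Pa$. As $|Pa|^2\le Ca^\top Va$, part (a) follows. ∎

## 6. Proof of Theorem 1(b) and (c)

The bias bound is again contained in Proposition 3. Put
$$T=D(u,v)\mathbf 1_{\rm acc},\qquad d=u-v,\qquad d^*=\theta-\theta^\circ,\qquad \Gamma=\tau^4h(k+\Delta^4).$$
We use $\Delta^2\le k+\Delta^4$ without comment.

At accepted points, $\nabla_uD=2\mu'(u)\circ d$. The other gradient, $\nabla_vD=2(\mu(v)-\mu(u))$, annihilates $L_0^{\mathbb C}$ by (5). So on $G_i$, (9) gives
$$\frac{\partial T}{\partial y_i}=w_iq_i,\qquad \frac{\partial T}{\partial w_i}=(y_i-\mu(u_i))q_i,\qquad\text{where } q=2K(\mu'(u)\circ d).\tag{15}$$

### 6.1 Approximating the gradient

Let $\Pi=MW$. This matrix has rank $k$ and bounded norm, and it vanishes on $L_0$. Also $P_0W\Pi=0$, and $I-\Pi$ maps $L$ into $L_0$. Put
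$$\zeta=\Pi\theta+\omega^{-1}M(w\circ\xi).$$
We claim that
$$\mathbb E|q-2\zeta/\omega|^2\mathbf 1_{\rm safe}\le C\Gamma .\tag{16}$$

Let $s_i=Q_{ii}+(\Pi\theta)_i^2$. Since $\Pi\theta=\Pi d^*$ lies in $L$,
$$\sum_is_i\le C(k+\Delta^2),\qquad \max_is_i\le Ch(1+\Delta^2).$$
The variables $w_j\xi_j$ are independent and centered, with bounded fourth moments, and $\sum_jM_{ij}^2\le CQ_{ii}$. Hence $\mathbb E|\zeta_i|^4\le Cs_i^2$.

Put $\alpha_i=|u_i-\theta_i|+|v_i-\theta_i|$. By (10) and Cauchy–Schwarz,
$$\mathbb E|\alpha\circ\zeta|^2\mathbf 1_{\rm safe}\le C\sum_i\big(\tau^2h+(d_i^*)^2\big)s_i\le C\Gamma .\tag{17}$$

At a safe point, $\Pi d=\Pi u=\zeta+\Pi\rho$. Applying (12) to the rows of $\Pi$ gives $\mathbb E|\Pi\rho|^2\le C\tau^4hk$.

Next consider $d_0=d-\Pi d\in L_0^{\mathbb C}$. Let $\widehat W$ be diagonal, with entries $\int_0^1\mu'(v_i+td_i)\,dt$. These entries have real part at least $2\kappa$ and differ from $W_{ii}$ by $O(\alpha_i)$. By (5), $P_0\widehat Wd=0$. Therefore
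$$2\kappa|d_0|^2\le\operatorname{Re}\langle d_0,\widehat Wd_0\rangle=-\operatorname{Re}\langle d_0,(\widehat W-W)\Pi d\rangle ,$$
and so
$$|d-\Pi d|\le C|\alpha\circ\Pi d| .\tag{18}$$
The right side is at most $C|\alpha\circ\zeta|+C|\Pi\rho|$. We conclude that
$$\mathbb E|d-\zeta|^2\mathbf 1_{\rm safe}\le C\Gamma .\tag{19}$$

Since $\zeta\in L^{\mathbb C}$, we have $K(w\circ\mu'(u)\circ\zeta)=\zeta$. Thus
$$q-\frac{2\zeta}\omega=2K\big(\mu'(u)\circ(d-\zeta)\big)-\frac2\omega K\big((w-\omega)\circ\mu'(u)\circ\zeta\big).$$
By (17) and (19), it remains to bound $\mathbb E|P((w-\omega)\circ W\zeta)|^2$. Integrate first over the independent centered $\xi_j$, use $|w_j|\le R$, and then apply (13). The result is at most
$$Ch\Big(|\Pi\theta|^2+\sum_j|Me_j|^2\Big)\le Ch(\Delta^2+k).$$
This proves (16).

### 6.2 From the gradient to the statistic

Let $F(Y)=\mathbb E_wT$, and define
$$F_0(Y)=2(\Pi\theta)^\top\xi+\sum_{i\ne j}M_{ij}\xi_i\xi_j .$$
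The function $F_0$ is affine in $Y_i$. Because $\mathbb Ew_i^2=0$, its slope is
$$2(\Pi\theta)_i+2\sum_{j\ne i}M_{ij}\xi_j=\mathbb E_w[2w_i\zeta_i/\omega].$$

By Lemma 2 and (15), $\mathbb E_w[T\mathbf 1_{G_i}]$ is also affine in $Y_i$, with slope $\mathbb E_w[w_iq_i\mathbf 1_{G_i}]$. It differs from $F$ by a term with negligible second moment. Efron–Stein in the variables $Y_i$, Jensen's inequality and (16) give
$$\operatorname{Var}(F-F_0)\le C\sum_i\mathbb E|q_i\mathbf 1_{G_i}-2\zeta_i/\omega|^2+\text{negligible}\le C\Gamma .$$
Also $\mathbb EF_0=0$, and $\mathbb EF-\Delta^2$ is negligible.

For the Monte Carlo error, apply Efron–Stein in the weights. By (3), (15) and (16),
$$\mathbb E\operatorname{Var}_wT\le C\tau^2\,\mathbb E|q|^2\mathbf 1_{\rm safe}+\text{negligible}\le C\tau^2(k+\Delta^4).$$
Together these estimates give
$$\mathbb E(\bar\Lambda-k-\Delta^2-F_0)^2\le C\varepsilon(k+\Delta^4).\tag{20}$$
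By Section 3.2, (20) also holds for the original responses, to which we now return.

### 6.3 The quadratic form

Put $\nu_0=W^{1/2}\Pi d^*$, which lies in the range of $Q$. Then
$$F_0=2\nu_0^\top Z+\sum_{i\ne j}Q_{ij}Z_iZ_j .$$

Inequality (18), with $u=\theta$ and $v=\theta^\circ$, together with (1) gives $|d^*-\Pi d^*|\le C\sqrt h\Delta^2$. Taylor's formula gives $\Delta^2=|W^{1/2}d^*|^2+O(|d^*|_\infty\Delta^2)$. Hence
$$\big||\nu_0|-\Delta\big|\le C\sqrt h\,\Delta^2 .$$

Choose $\nu$ in the range of $Q$ with $|\nu|=\Delta$ and $|\nu-\nu_0|\le C\sqrt h\Delta^2$. Then
$$|QZ+\nu|^2-(k+\Delta^2+F_0)=2(\nu-\nu_0)^\top Z+\sum_iQ_{ii}(Z_i^2-1).$$
The right side has second moment at most $Ch(\Delta^4+k)$. With (20), this proves part (b).

**Lemma 4.** If $h\to0$, $\nu$ lies in the range of $Q$, and $R_n=o_P(\sqrt k)$, then the Kolmogorov distance between $|QZ+\nu|^2+R_n$ and $\chi^2_k(|\nu|^2)$ tends to zero.

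*Proof.* Up to the constant $k+|\nu|^2$, the form $|Qz+\nu|^2$ is the sum of $\sum_i Q_{ii}(z_i^2-1)$ and the multilinear polynomial $2\nu^\top z+\sum_{i\ne j}Q_{ij}z_iz_j$. The first part is $o_P(\sqrt k)$, both at $Z$ and at a standard Gaussian vector.

The squared coefficients of the second part sum to at least $k+|\nu|^2$ for small $h$. Those involving index $i$ sum to at most $4Q_{ii}(1+|\nu|^2)$. So the invariance principle applies with $\delta=Ch$.

Finally, $\chi^2_k(|\nu|^2)$ gives mass at most $C\sqrt t$ to any interval of length $t\sqrt k$ with $t\le1$. This is immediate for $k=1$, and for $k\ge2$ it follows by splitting off an independent $\chi^2_{k-1}$. The $o_P(\sqrt k)$ terms therefore have no effect in the limit. ∎

We can now prove (c). Normality follows from (a) and Lyapunov's theorem, since $|Va|_\infty\le\sqrt h\,|Va|$. The chi-square approximation follows from (b) and Lemma 4.

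For uniformity of power it remains to treat $\Delta^2/\sqrt k\to\infty$. In that case (b) gives $\bar\Lambda=k+\Delta^2(1+o_P(1))$, and the same is true of $\chi^2_k(\Delta^2)$. The critical value is $k+O(\sqrt k)$, so both rejection probabilities tend to one. ∎

**Standard errors.** Let $\widetilde W$ and $\widetilde V$ be $W$ and $V$ evaluated at $\bar\theta$ clipped to $J^n$. We have $\widetilde V-V=\widetilde V(W-\widetilde W)V$, and (a) gives $\mathbb E(\bar\theta_i-\theta_i)^2\le Ch$ when $\varepsilon\le1$. Hence $a^\top\widetilde Va/a^\top Va\to1$ in probability, and the usual Wald intervals centered at $\bar\theta$ are valid.

## 7. Proof of Theorem 2

We construct priors on the null and the alternative that give exactly the same law of the data. The argument combines Chamberlain's non-identification idea [4] with quantitative moment matching in the spirit of [11]. Notation in this section and the next is local.

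**The design.** Put $m=\lfloor(\log n)/40\rfloor$ and $N=\lfloor n/(m+1)\rfloor$. There are $N$ strata. Stratum $s$ has $m$ observations with logit $\alpha_s$, and one special observation with logit $\alpha_s/2+\beta$. Leftover observations have logit zero. The null hypothesis is $\beta=0$.

The null leverages are at most $1/m$. The residual of the $\beta$ column on $L_0$ is the same in every stratum, so it adds at most $1/N$ to each leverage. Hence $p=N+1$ and $p/n\le h\le1/m+1/N$, which gives $h\sim p/n\sim40/\log n$.

**One stratum.** Put $x=e^{\alpha/2}$ and $d=2m+1$. Consider an outcome with $S$ ordinary successes and special response $y$, and let $j=2S+y\in\{0,\dots,d\}$. Its probability is
$$\frac{e^{\beta y}x^j}{C_\beta(x)},\qquad C_\beta(x)=(1+x^2)^m(1+e^\beta x).$$
Since $y$ is the parity of $j$,
$$e^{\beta y}x^j=\frac{1+e^\beta}2\,\{x^j-t(-x)^j\},\qquad t=\tanh(\beta/2).$$

Let $x_l=1+l/d$ for $0\le l\le d$, and let $\mathcal L_l$ be the Lagrange polynomials for these nodes. Then
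$$|\mathcal L_l(-x_i)|\le\frac{4^dd^d}{l!\,(d-l)!}\le(8e)^d .$$
Choose $\beta>0$ so that $t=(16e)^{-d}$. Since $d+1\le2^d$, the numbers
$$c_l=1-t\sum_i\mathcal L_l(-x_i)$$
are nonnegative. Interpolation is exact up to degree $d$, so for every outcome
$$\sum_ie^{\beta y}x_i^j=\frac{1+e^\beta}2\sum_lc_lx_l^j .\tag{21}$$

Under the alternative, give $x_i$ prior mass proportional to $C_\beta(x_i)$. Under the null, give $x_l$ prior mass proportional to $c_lC_0(x_l)$. By (21), the two laws of the stratum are proportional, and hence equal.

**Conclusion.** Use these priors independently across strata, and let $\Theta_1$ and $\Theta_0$ be their supports. The two laws of $Y$ coincide. This gives the stated inequality for every test.

On $\Theta_1$, the null score equation in each stratum is monotone, and its root satisfies $\alpha_s^\circ\in[\alpha_s,\alpha_s+2\beta]$. Since $0\le\alpha_s\le2\log2$, we have $\Theta_1\subset\Theta^\circ$ for large $n$.

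Each stratum contributes at least $\min_z\{z^2+(z/2+\beta)^2\}=4\beta^2/5$ to $|\theta-\theta^\circ|^2$. Also $\beta^2\ge4(16e)^{-4m-2}\ge cn^{-0.38}$. Thus $\Delta^2\ge cN\beta^2\ge\sqrt n$ for large $n$. ∎

## 8. Proof of Theorem 3

### 8.1 Sufficiency

The expansion is in the tradition of Portnoy [17] and Mammen [13]. Let $\ell$ be the log-likelihood, and put $H=ph$ and $t=V\xi$. The hypothesis gives $hH=H^2/p\to0$.

Since $\sum_jV_{ij}^2\le CP_{ii}$, we have $\mathbb Et_i^4\le CP_{ii}^2$ and $\mathbb Et_i^6\le CP_{ii}^3$. Therefore
$$\mathbb E\sum_it_i^4\le CH,\qquad \mathbb E|t|_\infty^6\le ChH\to0 .$$

The gradient of $\ell$ on $L$ at $\theta+t$ is $P\{Wt-\mu(\theta+t)+\mu(\theta)\}$, which has norm $O_P(\sqrt H)$. By (1), with probability tending to one, $\ell$ is $2\kappa$-strongly concave on the ball in $L$ of radius $r/\sqrt h$ about $\theta+t$. Since $\sqrt H=o(1/\sqrt h)$, concavity gives $\sup_L\ell=\ell(\theta+t)+O_P(H)$. Taylor's formula now yields
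$$2\{\sup_L\ell-\ell(\theta)\}=\xi^\top V\xi-\Phi/3+O_P(H),\qquad \Phi=\sum_i\mu''(\theta_i)t_i^3 .$$

The mean of the cubic term satisfies $|\mathbb E\Phi|\le C\sum_{i,j}|V_{ij}|^3\le CH$. For its variance, write
$$\Phi=a_{0j}+a_{1j}\xi_j+a_{2j}\xi_j^2+a_{3j}\xi_j^3,$$
with coefficients independent of $\xi_j$. Explicitly,
$$a_{2j}=3\sum_i\mu''(\theta_i)V_{ij}^2(t_i-V_{ij}\xi_j),\qquad a_{3j}=\sum_i\mu''(\theta_i)V_{ij}^3 .$$
Hence $\mathbb Ea_{2j}^2+a_{3j}^2\le ChP_{jj}^2$. Moreover,
$$\sum_j(a_{1j}+2a_{2j}\xi_j+3a_{3j}\xi_j^2)^2=|\nabla_\xi\Phi|^2\le C\sum_it_i^4 .$$
It follows that $\sum_j\mathbb E(a_{1j}^2+a_{2j}^2+a_{3j}^2)\le CH$. Efron–Stein gives $\operatorname{Var}\Phi\le CH$.

The same expansion holds for $L_0$. Subtracting,
$$\Lambda=|QZ|^2+O_P(\sqrt H+H)=|QZ|^2+o_P(\sqrt k).$$
Lemma 4 completes this part.

### 8.2 Sharpness

Take Poisson responses with $\theta=0$. There are $k$ blocks, each with $N$ strata. A stratum has $m$ observations with log-mean $\beta+\alpha$ and $m$ with log-mean $\beta-\alpha$. Here $\alpha$ belongs to the stratum and $\beta$ to the block. The null hypothesis sets every $\beta$ to zero.

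Then $p=k(N+1)$, $n=2mNk$ and $h=p/n$. Let $N\to\infty$ and $m\sim\sqrt kN/(2\gamma)$, so that $ph/\sqrt k\to\gamma$. Put
$$n_0=2mN,\qquad a=\frac N{2\sqrt{n_0}} .$$
Then $a^2\sim\gamma/(4\sqrt k)$ and $1/m=o(a^2)$.

Consider one block. Let $S_j^\pm$ be the two totals in stratum $j$, and let $S$ be the block total. The total fitted under the null is $n_0+F$, where
$$F=\sum_j\phi(S_j^+-S_j^-),\qquad \phi(x)=\sqrt{x^2+4m^2}-2m .$$
We have $x^2/(4m)-x^4/(64m^3)\le\phi(x)\le x^2/(4m)$ and $\phi\ge0$. So the summands have bounded moments, and their means tend to $1/2$. Thus $\|F-N/2\|_{L^4}=o(N)$.

The Poisson identity $\operatorname{Cov}(S_j^+,G(S_j^+))=m\,\mathbb E[G(S_j^++1)-G(S_j^+)]$ shows that the covariance of $S_j^++S_j^-$ with the $j$th summand is $m$ times an expected second difference of $\phi$. Since $0\le\phi''\le1/(2m)$, we get $0\le\operatorname{Cov}(S,F)\le N/2$.

Put $Z_*=(S-n_0)/\sqrt{n_0}$. Keep the $\alpha$'s at their null estimates and take $\beta=(Z_*-a)/\sqrt{n_0}$. With probability tending to one, $|\beta|\le1$ in every block, because $k\,\mathbb E\beta^4\le Ck/n_0^2\to0$. Twice the log-likelihood of the block then increases by
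$$2\beta S-2(e^\beta-1)(n_0+F)=(Z_*-a)^2-2\beta(F-N/2)-\tfrac13n_0\beta^3+O(n_0\beta^4+F\beta^2).$$

By the bounds above and $\mathbb EZ_*^3=n_0^{-1/2}$, the second and third terms have mean $o(a^2)+O(1/m)$ and variance $o(1)$. The quantity inside the last term has mean $O(1/m)$. Summing over the independent blocks,
$$\Lambda\ge\sum_{\rm blocks}(Z_*-a)^2+o_P(\sqrt k).$$

The sum has the form $|QZ+\nu|^2$, with $|\nu|^2=ka^2\sim\gamma\sqrt k/4$. By Lemma 4 it is asymptotically noncentral chi-square with this noncentrality. Along any subsequence on which $k$ is constant or tends to infinity, its limiting rejection probability exceeds the nominal level. ∎

## 9. Consequences and scope

**Partially linear and additive models.** Suppose the true natural parameter is
$$\theta_i^\dagger=z_i^\top\alpha+\sum_{j=1}^dm_j(x_{ij}),\qquad x_{ij}\in[0,1],$$
with values in a fixed compact subset of the interior of $J$. Suppose the $m_j$ have uniformly bounded Hölder norms of order $s$. Let $L$ be spanned by an intercept, the linear covariates, and, for each component, splines of fixed degree at least $s$ with $N$ equal pieces. Let $L_0$ omit the first component.

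If $m_1$ is constant, some $\theta\in L_0$ satisfies $|\theta-\theta^\dagger|\le C\sqrt n\,dN^{-s}$. When this bound tends to zero, so do the Kullback–Leibler and total variation distances between the two laws of $Y$. Under the conditions of Theorem 1(c), referring $\bar\Lambda$ to $\chi_k^2$ therefore gives an asymptotically exact test that $m_1$ is constant.

For binary responses, balanced designs and fixed $d$, this covers every $s>1/2$ and any $o(n/\log n)$ number of linear covariates. The statement concerns series fits, not the kernel statistic of [8].

**Incidental parameters.** Consider logistic panels with $N$ units, $T$ periods and unit-specific coefficients, the setting of the Neyman–Scott problem [15]. If $h=O(1/T)$, Theorem 1 gives efficient inference as soon as $T\to\infty$ and $T\ge C\log N$. Corrections of a fixed order [1] require $T$ to grow polynomially in $N$. The design in Theorem 2 is such a panel, so the logarithmic rate cannot be improved in general.

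**Scope.** The results assume a canonical link in the sense of [14], known dispersion and bounded linear predictors. The power statement also requires a bounded null projection $\theta^\circ$. The threshold $n/\log n$ is proved sharp for logistic regression, in the worst case over designs, and special designs can allow more [19]. I do not claim that $\log^4n$ is optimal for unbounded responses. The constants in Section 2 were chosen for the proof and are very conservative, and I make no claim about performance at moderate sample sizes.
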